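\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Kl}{\mathcal{K}l}
\newcommand{\Wt}{\widetilde{W}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{On the random matrix statistics of perturbed quantum cat maps}
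\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A weak nonlinear shear is expected to turn the arithmetic spectrum of a
quantum cat map into a random matrix spectrum. We prove that it does, for
explicit perturbations that contain no random parameter. If the inverse
Planck constant $N$ is a split prime modulo which the map has nearly maximal
order, and the shear has strength $\kappa N^{-3/2}$ with $\kappa$ growing
slowly, then the local statistics of the eigenphases converge to those of the
circular orthogonal ensemble. We also identify the random matrix that governs
the transition.
\end{abstract}

\noindent Mathematics Subject Classification: 81Q50, 11T23, 60B20

\section{Introduction}

Bohigas, Giannoni and Schmit~\cite{BGS84} conjectured that the energy levels
of a classically chaotic system are correlated, on the scale of their mean
spacing, like the eigenvalues of a large random matrix. The quantum cat maps of
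Hannay and Berry~\cite{HB80} are a well known exception, since their
eigenphases lie on a lattice~\cite{HB80,Kea91}. Basilio de Matos and Ozorio de
Almeida~\cite{BO95} composed a cat map with a weak nonlinear shear and found
numerically that random matrix statistics then appear. Keating and
Mezzadri~\cite{KM00} observed that a single shear produces the statistics of
the circular orthogonal ensemble (COE), even when the classical map has no
time-reversal symmetry. They traced this to an antiunitary
\emph{pseudo-symmetry} of the propagator.

In this paper we prove that the COE statistics do occur. The cat map and the
shape of the shear are fixed, and the only average is the one over the
spectrum of a single matrix. The strength of the shear is
$\kappa N^{-3/2}$, where $N$ is the dimension of the Hilbert space. The
transition takes place when $\kappa$ is of order one, and we reach the random
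matrix limit as soon as $\kappa$ tends to infinity, for example with
$\kappa=\log\log N$. We know of no earlier proof of random matrix statistics
on the scale of the mean spacing for a deterministic family of quantized
Anosov maps. The conjecture for a shear of fixed strength is not settled here.

The randomness comes from arithmetic. The multiplicativity of the
quantization~\cite{KR00,Mez02} provides a commutative group of symmetries of
the cat map, the Hecke operators. In the basis of their joint eigenfunctions
the entries of the perturbation are exponential sums. We show that, as the
energy varies, these sums become independent random variables, on and off the
diagonal. Near a typical energy the perturbed map therefore behaves like a
deformed Wigner matrix. Thus the symmetries that make the unperturbed spectrum
exceptional are also what allows us to prove universality for the perturbed
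one.

The paper is arranged as follows. Section~\ref{maps} introduces the perturbed
maps and states the results. In section~\ref{hecke} we compute the matrix of
the perturbation in the Hecke basis, and in section~\ref{indep} we prove that
its entries are asymptotically independent. Section~\ref{distant} removes the
influence of distant levels and completes the reduction to a random matrix,
whose statistics are determined in section~\ref{strong}. The theorems that we
quote are stated in appendices~\ref{appA} and~\ref{appB}, and
appendix~\ref{appC} shows that suitable primes exist.

\section{The perturbed cat maps}
\label{maps}

Fix a hyperbolic element of the theta group,
\[
A=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL(2,\Z),\qquad |\Tr A|>2,\qquad
ab\equiv cd\equiv0\bmod 2 .
\]
Its propagator $U_N(A)$ is a unitary operator on $\mathrm{L}^2(\Z/N\Z)$, where
$2\pi\hbar=1/N$. It is determined by the exact Egorov property up to a phase,
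which will play no role~\cite{HB80,KR00,Mez02}. Fix also a smooth real function
\[
V(q)=\sum_{k\ge1}\bigl(\alpha_k\cos2\pi kq+\beta_k\sin2\pi kq\bigr),\qquad
\sigma_+^2:=\sum_k\alpha_k^2,\qquad \sigma_-^2:=\sum_k\beta_k^2 .
\]
For small $t$, the composition of $A$ with the shear
$(q,p)\mapsto(q,p+tV'(q))$ is an area-preserving Anosov diffeomorphism of the
torus. We write $t=\kappa N^{-3/2}$ with $\kappa>0$. The standard quantization
of this map~\cite{BO95,KM00} is then
\begin{equation}
\label{U}
[U_{N,\kappa}\Phi](Q):=\rme\bigl(\kappa N^{-1/2}V(Q/N)\bigr)\,[U_N(A)\Phi](Q),
\qquad \rme(x):=\exp(2\pi\rmi x).
\end{equation}

Let $\theta_j$, $j\in\Z$, be the eigenphases of $U_{N,\kappa}$, listed in
increasing order with multiplicity and extended with period $2\pi$. The local
statistics are described by the point process
\[
\Xi_{N,\kappa}:=\Bigl\{\frac N{2\pi}(\theta_j-\theta)\Bigr\}_{j\in\Z},\qquad
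\theta\ \text{uniform in }[0,2\pi).
\]
We denote by $\Sine$ the local limit, with unit density, of the spectra of the
COE and of the Gaussian orthogonal ensemble.

A prime $N$ is called \emph{split} if $(\Tr A)^2-4$ is a nonzero square modulo
$N$. The order of $A$ modulo $N$ then divides $N-1$, and we put
\[
g:=\frac{N-1}{\ord(A,N)},\qquad \vartheta:=\frac1{2000}.
\]
All but one of the eigenvalues of $U_N(A)$ have multiplicity $g$. Our main
result is the following.

\begin{theorem}
\label{th1}
Suppose that $\sigma_+\sigma_-\neq0$. Let $N\to\infty$ through split primes,
and let $\kappa=\kappa(N)$ satisfy
\begin{equation}
\label{range}
\kappa\to\infty,\qquad \kappa\le(\log N)^{\vartheta},\qquad g=o(\kappa^2).
\end{equation}
Then $\Xi_{N,\kappa}$ converges in distribution to $\Sine$. Moreover, the
empirical distribution of the $N$ spacings $N(\theta_{j+1}-\theta_j)/2\pi$
converges to the spacing distribution of the COE.
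\end{theorem}

The simplest admissible shear is $V(q)=\cos2\pi q+\sin2\pi q$. No assumption
is made on the reversibility of $A$, so the symmetry class is the one found
in~\cite{KM00}. Even functions $V$ have to be excluded, since they conserve
parity; odd functions are excluded by our method. The last condition
in~\eqref{range} says that the width $\kappa\sqrt g$ to which a degenerate
level is broadened is much larger than the distance $g$ between such levels.
It is a condition of the type that occurs in Artin's conjecture on primitive
roots, and it leads to the next statement.

\begin{corollary}
\label{cor1}
Suppose that $\sigma_+\sigma_-\neq0$, and take $\kappa=\log\log N$.
\begin{itemize}
\item[(i)] The conclusion of theorem~\ref{th1} holds along an infinite
sequence of primes for every $A$, except possibly for those whose eigenvalues
lie in one of at most two real quadratic fields.
\item[(ii)] Under the generalized Riemann hypothesis it holds for every $A$,
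along a set of relative density one in the split primes.
\end{itemize}
\end{corollary}

Theorem~\ref{th1} follows from a description of the whole transition.
Consider \emph{levels} $\rho=(l,r)$, with $l\in\Z$ and $r\in\Z/g\Z$. A level has
\emph{energy} $E_\rho=gl$ and \emph{parity} $(-1)^{l+r(N-1)/g}$. Let $\Wt$ be
the real symmetric random matrix with entries
\begin{equation}
\label{Wt}
\Wt_{\rho\rho'}:=
\begin{cases}
\sum_k\alpha_kY^{(k)}_{\rho\rho'}&\text{if $\rho$ and $\rho'$ have the same parity,}\\[2pt]
\sum_k\beta_kY^{(k)}_{\rho\rho'}&\text{otherwise.}
\end{cases}
\end{equation}
Here the variables $Y^{(k)}_{\rho\rho'}=Y^{(k)}_{\rho'\rho}$ are independent
apart from this symmetry, and have the semicircle density
$\sqrt{4-y^2}/2\pi$ on $[-2,2]$. The entries of $\Wt$ are bounded and centred,
and their variances $\sigma^2_{\rho\rho'}$ equal $\sigma_+^2$ or $\sigma_-^2$.
With $E$ denoting the diagonal matrix of energies, define
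\begin{equation}
\label{H}
H:=E+\kappa\Wt\quad\text{on the levels with}\quad |E_\rho|\le R:=(\log N)^{1/8}.
\end{equation}

\begin{theorem}
\label{th2}
Let $N\to\infty$ through split primes, with $\kappa\le(\log N)^\vartheta$ and
$g\le(\log N)^{2\vartheta}$. Let $s$ be uniform in $[0,g)$ and independent of
$H$. Then $\Xi_{N,\kappa}$ can be coupled with $H-s$ in such a way that the
following holds for each fixed $T$, with probability $1-o(1)$. The points of
$\Xi_{N,\kappa}$ and the eigenvalues of $H-s$ can be indexed in increasing
order so that two points with the same index differ by $o(1)$ whenever one of
them lies in $[-T,T]$.
\end{theorem}

Several earlier results are close to ours. Kurlberg and Rudnick~\cite{KR05}
conjectured that the diagonal matrix elements in the Hecke basis are
distributed like sums of independent semicircular variables.
Katz~\cite[chapter~14]{Kat12} proved the semicircle law for the sums that
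represent them at split primes, and section~\ref{indep} rests on his theory.
What we add is the joint distribution of the off-diagonal elements at different
energies. The matrix~\eqref{H} is of Rosenzweig--Porter type~\cite{RP60}. For
Gaussian entries of equal variance the universality of such matrices is due to
Landon, Sosoe and Yau~\cite{LSY19}; we reduce our case to a theorem of
Erd\H{o}s, Kr\"uger and Schr\"oder~\cite{EKS19}. For other models of quantum
chaos there are physical derivations by supersymmetry~\cite{GA04,PW14}, and
rigorous results for smoothed statistics after an average over a random
ensemble~\cite{MO26,Moy26}. We do not treat inert primes, or shears in two
directions, for which the unitary class is expected.

From now on $N$ is a large split prime, and $C$ denotes positive constants that
depend at most on $V$.

\section{The Hecke operators}
\label{hecke}

Write $\F=\Z/N\Z$, $N_*=N-1$ and $\psi(x)=\rme(x/N)$. For a row vector
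$n\in\F^2$ let
\[
[T(n)\Phi](Q):=\psi(n_1Q+n_1n_2/2)\,\Phi(Q+n_2),
\]
where the division takes place in $\F$. These operators differ from the
Weyl--Heisenberg operators of~\cite{Mez02} by the sign $(-1)^{n_1n_2}$, which is
preserved by the theta group. Egorov's theorem therefore reads
$U_N(A)^{-1}T(n)U_N(A)=T(nA)$. The $T(n)$ act irreducibly. For each
$B\in\SL(2,\F)$ there is a unitary operator, unique up to a phase, that
conjugates every $T(n)$ into $T(nB)$.

Choose $B$ such that $B^{-1}AB=\mathrm{diag}(\lambda^{-1},\lambda)$ modulo $N$,
and conjugate by the corresponding operator. Then $U_N(A)$ becomes a scalar
multiple of $D_\lambda$, where
\[
[D_t\Phi](x):=\Phi(tx),\qquad t\in\F^\times .
\]
The $D_t$ are the Hecke operators. Their joint eigenfunctions are the
multiplicative characters $\chi$, with $\chi(0)=0$, together with the delta
function at the origin, which shares an eigenspace with the trivial character
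(compare~\cite{DGI95}). Multiplication by $\rme(kQ/N)$, which is $T(k,0)$,
becomes $T(kv_1,kv_2)$, where $(v_1,v_2)$ is the first row of $B$. Since
$N\nmid b$, the vector $(1,0)$ is not an eigenvector of $A$ modulo $N$, and so
$v_1v_2\ne0$.

The next lemma is a form of the pseudo-symmetry of~\cite{KM00}.

\begin{lemma}
\label{real}
There is an orthonormal basis of Hecke eigenfunctions in which every real
function of $Q$ has a real matrix.
\end{lemma}

\begin{proof}
In the original representation define the antiunitary involution
\[
[\Theta\Phi](Q):=\psi(uQ^2)\,\overline{\Phi(Q)},\qquad u:=(d-a)/2b\in\F .
\]
It commutes with real functions of $Q$, and $\Theta T(n)\Theta=T(n\Omega)$ with
$\Omega=\bigl(\begin{smallmatrix}-1&0\\-2u&1\end{smallmatrix}\bigr)$. The matrix
$\Omega A$ has trace $0$ and determinant $-1$, so $\Omega A\Omega=A^{-1}$. Hence
$\Omega$ exchanges the two eigenlines of $A$. It follows that $\Theta$
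conjugates each Hecke operator $D_t$ into a scalar multiple of $D_t^{-1}$. The
scalar is $1$, because $\Tr D_t=1$ for $t\neq1$. Therefore $\Theta$ preserves
every joint eigenspace, and we may choose the basis to consist of vectors fixed
by $\Theta$.
\end{proof}

We denote this basis by $\varphi_\chi$, where $\chi$ runs over all characters,
together with one extra vector $\varphi_*$ in the eigenspace of the trivial
character. For nontrivial $\chi$ we have
$\varphi_\chi=\omega_\chi\chi/\sqrt{N_*}$ with $|\omega_\chi|=1$. For
$1\le k<N/2$ define the real numbers
\[
X^{(k)}(\chi,\chi'):=\sqrt N\,\bigl\langle\bigl(\cos(2\pi kQ/N)+\sin(2\pi kQ/N)\bigr)
\varphi_{\chi'},\varphi_\chi\bigr\rangle .
\]
The operator $D_{-1}$ conjugates $T(n)$ into $T(-n)$. Hence only the cosine
contributes if $\chi(-1)=\chi'(-1)$, and only the sine contributes otherwise.
In either case $X^{(k)}$ is $\sqrt N$ times the matrix element of
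$\rme(kQ/N)$, up to a factor $1$ or $-\rmi$.

We shall fix a character $\chi$ and describe the others as $\chi\rho$. For a
triple $\tau=(\rho,\rho',k)$ put $\nu=k^2v_1v_2$ and
\begin{equation}
\label{S}
f_\tau(t):=\rho'(t)\,(\rho/\rho')(t-1)\,\psi\Bigl(\frac{\nu}{t-1}\Bigr),\qquad
S_\tau(\chi):=\frac1{\sqrt N}\sum_{t\ne0,1}\chi(t)f_\tau(t).
\end{equation}
Different values of $k$ give different nonzero values of $\nu$. The matrix
element of $T(kv_1,kv_2)$ is a sum over $x$ of
$\overline{\chi\rho}(x)\,\chi\rho'(x+kv_2)\,\psi(kv_1x+\nu/2)$. Substituting
$x=kv_2/(t-1)$, we obtain
\begin{equation}
\label{XS}
X^{(k)}(\chi\rho,\chi\rho')=\zeta_\tau\,\overline{\omega_{\chi\rho}}\,
\omega_{\chi\rho'}\,\frac N{N_*}\,S_\tau(\chi)
\end{equation}
whenever $\chi\rho$ and $\chi\rho'$ are nontrivial. The factor $\zeta_\tau$ has
modulus one and does not depend on $\chi$. Weil's bound gives
$|S_\tau(\chi)|\le2$ for all $\chi$. The matrix elements of $T(kv_1,kv_2)$ that
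involve the delta function are at most $N_*^{-1/2}$ in modulus. So all the
$X^{(k)}$ are bounded, including those that involve $\varphi_*$.

Finally, we identify the characters $\rho$ with levels. Choose a generator
$\xi$ of the character group such that $\xi(\lambda)=\rme(g/N_*)$, and write
$\rho=\xi^{l+rN_*/g}$ with $-N_*/2<gl\le N_*/2$. Then
$\rho(\lambda)=\rme(E_\rho/N_*)$, and $\rho(-1)$ is the parity of $(l,r)$.
Define
\begin{equation}
\label{W}
W_{\rho\rho'}:=\sum_{k<N/2}\alpha_kX^{(k)}(\chi\rho,\chi\rho')
\end{equation}
if $\rho$ and $\rho'$ have the same parity, and use $\beta_k$ in place of
$\alpha_k$ otherwise. As $V$ is smooth, $W$ differs by $O(N^{-1})$ in norm from
the matrix of $\sqrt N\,V(Q/N)$ on the vectors $\varphi_{\chi\rho}$.

\section{Independence of the matrix elements}
\label{indep}

Choose $\chi$ uniformly at random, and multiply the basis vectors by
independent random signs. The signs have no effect on any spectrum. The matrix
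$W$ is now random, and we compare it with~\eqref{Wt}.

\begin{proposition}
\label{moments}
Let $n\le\log N$. For any $n$ pairs of characters, not necessarily distinct,
\[
\Bigl|\,\E\prod_{i=1}^nW_{\rho_i\rho_i'}-\E\prod_{i=1}^n\Wt_{\rho_i\rho_i'}\Bigr|
\le(Cn)^{Cn}N^{-1/2}.
\]
\end{proposition}

We use the notation and the facts (i)--(v) of appendix~\ref{appA}. Let
$\mathcal F_\tau$ be the sheaf of rank one on $\Gm\setminus\{1\}$ with trace
function $f_\tau$. It is tame at $0$ and $\infty$, and has Swan conductor one
at $t=1$. Let $\cP_\tau$ be the extension by zero of $\mathcal F_\tau(1/2)[1]$
to $\Gm$. This is a geometrically irreducible perverse sheaf, pure of weight
zero, with Euler characteristic two. The Mellin transforms of the trace
functions of $\cP_\tau$ and $\cP_\tau^\vee$ are $-S_\tau$ and
$-\overline{S_\tau}$. Two triples are called \emph{equivalent} if they have the
same $k$ and the same unordered pair $\{\rho,\rho'\}$.

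\begin{lemma}
\label{group}
For any finite family of pairwise inequivalent triples, the geometric Tannakian
group of $\bigoplus_\tau\cP_\tau$ contains $\prod_\tau\SL_2$.
\end{lemma}

\begin{proof}
The only singularity of $\cP_\tau$ in $\Gm$ is $t=1$, so $\cP_\tau$ is not
isomorphic to a nontrivial translate of itself. By (iii), its group contains
$\SL_2$. Thus $\cP_\tau\otimes\cP_\tau^\vee$ is the sum of the unit object and
an irreducible object of dimension three, the adjoint. We show that the adjoint
determines $\tau$ up to equivalence.

Put $\eta=\rho/\rho'$. For $x\neq0,1$, the substitution $y=(xt-1)/(t-1)$ maps
$\Gm\setminus\{1,1/x\}$ onto $\Gm\setminus\{1,x\}$, and gives
\[
f_\tau(xt)\,\overline{f_\tau(t)}=\rho'(x)\,\eta(y)\,
\psi\Bigl(\frac{\nu\,(1+x-y-x/y)}{x-1}\Bigr).
\]
The same identity holds for the corresponding sheaves. The sum over all
$y\in\Gm$ is a twisted Kloosterman sum, and the missing points $y=1$ and $y=x$
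contribute $\rho'(x)$ and $\rho(x)$. By excision, the restriction of
$\cP_\tau*_!\cP_\tau^\vee$ to $x\ne1$ is therefore built geometrically from
$\cL_{\rho}[1]$, $\cL_{\rho'}[1]$ and $\cK_\tau[1]$, where
\[
\cK_\tau:=\cL_{\rho'(x)}\otimes\cL_{\eta(x-1)}\otimes\cL_{\psi(2\nu/(x-1))}
\otimes h^*\Kl_\eta,\qquad h(x):=\frac{\nu^2x}{(x-1)^2}.
\]
The map $h$ is a double cover. It is branched over the point $-\nu^2/4$, where
$\Kl_\eta$ is lisse. Hence $\Kl_\eta$ is not isomorphic to its twist by the
quadratic character of this cover, and its pull-back is geometrically
irreducible. It follows that the adjoint is the middle extension of
$\cK_\tau[1]$.

We now use (iv). Since $h$ has a simple zero at $x=0$, the characters of the
local monodromy of $\cK_\tau$ at this point are $\rho$ and $\rho'$. Near $x=1$
we have $\sqrt{h(x)}=\nu/(x-1)+O(1)$. Hence the wild inertia group at $x=1$ acts
through the characters of $\cL_{\psi((2\nu\pm2\nu)/(x-1))}$, one of which is
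trivial while the other determines $\nu$. Inequivalent triples therefore have
non-isomorphic adjoints.

The group of the direct sum maps to $\prod_\tau\mathrm{PGL}_2$, and maps onto
each factor. By Goursat's lemma, its image in a product of two factors is
either everything or the graph of an automorphism. Every automorphism of
$\mathrm{PGL}_2$ is inner, so in the second case the two adjoints would be
isomorphic. The group thus maps onto every pair of factors. As
$\mathrm{PGL}_2$ is simple and nonabelian, it maps onto the whole product, and
its commutator subgroup is $\prod_\tau\SL_2$.
\end{proof}

\begin{lemma}
\label{mellin}
Let the triples $\tau$ be pairwise inequivalent, and let
$m_\tau,m_\tau'\ge0$ be integers with sum $n\geq1$. Up to an error of at most
$(Cn)^{Cn}N^{-1/2}$, the average
\begin{equation}
\label{avg}
\frac1{N_*}\sum_\chi\prod_\tau S_\tau(\chi)^{m_\tau}\,\overline{S_\tau(\chi)}^{\,m'_\tau}
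\end{equation}
is zero if some $m_\tau+m'_\tau$ is odd, and equals $\prod_\tau\E Y^{2m_\tau}$
if $m_\tau=m'_\tau$ for all $\tau$. Here $Y$ is semicircular.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the $!$-convolution of $m_\tau$ copies of $\cP_\tau$ and
$m'_\tau$ copies of $\cP^\vee_\tau$, over all $\tau$. By orthogonality of
characters, \eqref{avg} is $(-1)^n$ times the trace of Frobenius on the stalk of
$\mathcal N$ at $1$. By (ii), this stalk has cohomology only in degrees $-1$ and
$0$, and the eigenvalues in degree $-1$ have modulus at most $N^{-1/2}$.

In the coordinates $y_i=1/(t_i-1)$, the stalk is the cohomology of a
hypersurface of degree at most $n$ in affine $n$-space, with the hyperplanes
$y_i=0$ and $y_i=-1$ removed. The coefficients are a product of Kummer sheaves
and an Artin--Schreier sheaf of linear functions. By (v), the total dimension
is at most $(Cn)^{Cn}$. This accounts for the error term.

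Negligible objects have no cohomology in degree $0$. By (ii), the stalk in
degree $0$ is therefore the multiplicity space of $\delta_1$ in the middle
convolution. This is the space of invariants of the geometric Tannakian group
in the corresponding tensor product, and lemma~\ref{group} applies. If
$m_\tau+m'_\tau$ is odd, then $-1\in\SL_2$ acts by $-1$, and there are no
invariants. If $m_\tau=m_\tau'$ for all $\tau$, the invariants of
$\prod\SL_2$ are the same as those of $\prod\mathrm{GL}_2$. They are spanned by
products of the duality morphisms, which are defined over $\F$, so Frobenius
acts on them trivially. Their dimension is a product of Catalan numbers, and
these are the even moments of $Y$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{moments}]
The sums $\sum|\alpha_k|$ and $\sum|\beta_k|$ are finite, and their tails beyond
$N/2$ are $O(N^{-2})$. So it suffices to compare a product of $n$ variables
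$X^{(k)}(\chi\rho,\chi\rho')$ with the corresponding product of variables
$Y^{(k)}_{\rho\rho'}$. Regard each factor as an edge joining $\rho$ to $\rho'$,
coloured by $k$. The event that $\chi\rho$ is trivial for one of the vertices
has probability at most $2n/N_*$, and is absorbed in the error.

If some vertex has odd degree, both expectations vanish, the first because of
the random signs. If every coloured edge occurs an even number of times,
\eqref{XS} expresses the product through the $|S_\tau|^2$, and the second case
of lemma~\ref{mellin} applies.

In the remaining case all degrees are even, but some coloured edge occurs an odd
number of times. The expectation for the $Y$'s is then zero. Decompose the graph
into cycles and orient them. Fix one triple $\tau$ in each equivalence class.
For an edge that agrees with its orientation we use~\eqref{XS}. For an edge that
does not, we use the complex conjugate of~\eqref{XS}, which is legitimate since
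$X^{(k)}$ is real. The phases $\omega$ cancel around each cycle. The product is
thus a bounded constant times the summand in~\eqref{avg}, and the first case of
lemma~\ref{mellin} applies.
\end{proof}

\begin{corollary}
\label{couple}
Suppose that $g\le R$. The matrices $W$ and $\Wt$ can be coupled so that their
restrictions to the levels with $|E_\rho|\le R$ satisfy
$\E\|W-\Wt\|\le C(\log N)^{-1/8}$.
\end{corollary}

\begin{proof}
There are at most $3R$ levels, and so $D\le C(\log N)^{1/4}$ entries, all lying
in a fixed interval. Let $F$ be a function of these entries that vanishes at
the origin and is $1$-Lipschitz for the maximum norm. Put
$m=\lfloor(\log N)^{1/2}\rfloor$. Applying Jackson's approximation in each
variable, we find a polynomial of degree at most $m$ in each variable that
differs from $F$ by at most $CD/m$. The sum of the moduli of its coefficients is
at most $C^{mD}$. Since $mD\le C(\log N)^{3/4}$, proposition~\ref{moments} gives
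\[
|\E F(W)-\E F(\Wt)|\le CD/m+N^{-1/3}\le C(\log N)^{-1/4}.
\]
By Kantorovich duality there is a coupling in which the largest entry of
$W-\Wt$ has expected modulus at most $C(\log N)^{-1/4}$. The operator norm is at
most $3R$ times larger.
\end{proof}

\section{Removal of the distant levels}
\label{distant}

Corollary~\ref{couple} controls only a small part of $W$. The other levels
cannot simply be ignored: their second order contribution
$\sum_\mu W_{\rho\mu}^2/E_\mu$ diverges logarithmically in absolute value, and
is small only because the two sides of the spectrum cancel. We remove them one
dyadic shell at a time.

\subsection{Elimination of shells}

Consider the equation $(G(z)^{-1}+P)\Psi=0$, where $G(z)$ is diagonal and $P$
is a symmetric matrix. \emph{Eliminating} a set $\cS$ of levels means replacing
$P$ by the restriction to the remaining levels of
\begin{equation}
\label{elim}
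P-PG_\cS(1+PG_\cS)^{-1}P=(1+PG_\cS)^{-1}P,
\end{equation}
where $G_\cS$ equals $G$ on $\cS$ and vanishes elsewhere. When the inverse
exists this is a Schur complement, and it preserves the dimension of the space
of solutions. It can be carried out in stages, and it makes sense even if $G$
vanishes somewhere on $\cS$. We shall take
\begin{equation}
\label{G}
G_\rho(z)=\frac1{E_\rho-z}\qquad\text{or}\qquad
G_\rho(z)=\frac\pi{N_*}\cot\frac{\pi(E_\rho-z)}{N_*}.
\end{equation}
In both cases, for complex $z$ with $|z|\le|E_\rho|/2$,
\begin{equation}
\label{Gb}
|G_\rho(z)|\le C/|E_\rho|,\qquad |G_\rho(z)-G_\rho(0)|\le C|z|/E_\rho^2 .
\end{equation}

Choose a \emph{base radius} $R_0\ge g$ and put $n_j=2^jR_0$. Let
$\cB_j=\{|E_\rho|\le n_j\}$, $\cS_0=\cB_0$ and $\cS_j=\cB_j\setminus\cB_{j-1}$.
The set $\cB_j$ contains at most $3n_j$ levels. Let $w$ be the diagonal matrix
equal to $n_j$ on $\cS_j$, and write
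\[
\|M\|_w:=\|w^{-1/2}Mw^{-1/2}\|.
\]
For $j\ge1$, we call the shell $\cS_j$ \emph{$\varepsilon$-good} for $W$ if
\begin{gather}
\|\kappa W_{\cB_j\cS_j}\|_w\le\varepsilon,\qquad
\|\kappa W_{\cS_j\cS_j}\|_w\le\varepsilon\,2^{-j/10},\label{g1}\\
\|\kappa^2W_{\cB_{j-1}\cS_j}\,G(0)\,W_{\cS_j\cB_{j-1}}\|_w\le\varepsilon^22^{-j/10}.
\label{g2}
\end{gather}
The same definition applies to $\Wt$, and so does the next lemma.

\begin{lemma}
\label{shell}
There is an absolute constant $\varepsilon_0\in(0,1/8)$ with the following
property. Let $\varepsilon\le\varepsilon_0$ and $|z|\le R_0/2$. Suppose that
$P=\kappa W+\Delta_J(z)$ on $\cB_J$, where $\Delta_J$ is analytic and
$\|\Delta_J\|_w\le\frac12\varepsilon2^{-J/20}$, and that the shells
$\cS_{j+1},\dots,\cS_J$ are $\varepsilon$-good. Then these shells can be
eliminated. The result is $\kappa W+\Delta_j(z)$ on $\cB_j$, where $\Delta_j$ is
analytic and
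\begin{equation}
\label{Dj}
\|\Delta_j\|_w\le2^{(J-j)/20}\|\Delta_J\|_w+C\varepsilon^22^{-j/10}\le\varepsilon .
\end{equation}
The map $\Delta_J\mapsto\Delta_j$ has Lipschitz constant $2^{(J-j)/20}$ for
$\|\cdot\|_w$.
\end{lemma}

\begin{proof}
Consider the elimination of one shell $\cS=\cS_i$. Put
$K=\kappa w^{-1/2}Ww^{-1/2}$, $\delta=w^{-1/2}\Delta_iw^{-1/2}$ and
$\Gamma=wG_\cS$. By~\eqref{Gb}, $\|\Gamma(z)\|\le C$ and
$\|\Gamma(z)-\Gamma(0)\|\le C2^{-i}$. The new value of $\delta$ is the
restriction to $\cB_{i-1}$ of
\[
\delta-(K+\delta)\,\Gamma\,\bigl(1+(K+\delta)_{\cS\cS}\Gamma\bigr)^{-1}(K+\delta).
\]
For $\|\delta\|\le\varepsilon$ the inverse exists by~\eqref{g1}, and this
expression is Lipschitz in $\delta$ with constant $1+C\varepsilon\le2^{1/20}$.
At $\delta=0$ it equals
\[
-K\Gamma(0)K-K\bigl(\Gamma(z)-\Gamma(0)\bigr)K
+K\Gamma K_{\cS\cS}\Gamma(1+K_{\cS\cS}\Gamma)^{-1}K .
\]
By~\eqref{g1} and~\eqref{g2}, each of the three terms has norm at most
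$C\varepsilon^22^{-i/10}$ on $\cB_{i-1}$. Hence
$\|\Delta_{i-1}\|_w\le2^{1/20}\|\Delta_i\|_w+C\varepsilon^22^{-i/10}$, and the
lemma follows by induction.
\end{proof}

After an elimination the equation depends nonlinearly on $z$. We shall use the
following consequence of Weyl's inequality. Suppose that $H_0$ and $\Delta(z)$
are Hermitian for $z$ in a real interval, and that $\|\Delta'(z)\|\le\eta\le1/2$
there. Then the ordered eigenvalues $\mu_i(z)$ of $H_0+\Delta(z)-z$ satisfy
\begin{equation}
\label{branch}
|\mu_i(z)-\mu_i(z')+z-z'|\le\eta\,|z-z'|.
\end{equation}
Each $\mu_i$ has at most one zero. Away from the ends of the interval, this zero
moves by at most $2\delta$ if $\Delta$ is changed by at most $\delta$ in norm.

\subsection{The shells of the Hecke matrix}

Assume the hypotheses of theorem~\ref{th2}. Choose $R_0$ and an integer $j_1$
such that
\[
(\log N)^{9\vartheta}\le R_0<2(\log N)^{9\vartheta},\qquad R=2^{j_1}R_0 .
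\]

\begin{lemma}
\label{goodW}
With probability $1-o(1)$, all the shells are $\varepsilon_0$-good for $W$ with
the second choice in~\eqref{G}, and those with $j\le j_1$ are also
$\varepsilon_0$-good with the first.
\end{lemma}

\begin{proof}
Let $b_\mu=O(1/n_j)$ be deterministic numbers indexed by $\cS_j$. For
$\rho,\rho'\in\cB_j$ put
\[
Z_{\rho\rho'}:=\sum_{\mu\in\cS_j}b_\mu\bigl(W_{\rho\mu}W_{\mu\rho'}
-\delta_{\rho\rho'}\sigma^2_{\rho\mu}\bigr).
\]
If $W$ is replaced by $\Wt$, the product of two different terms $\mu,\mu'$ has
mean zero unless $\mu,\mu'\in\{\rho,\rho'\}$. Proposition~\ref{moments} with
$n\le4$ therefore gives
\[
\E|Z_{\rho\rho'}|^2\le C(n_j^{-1}+N^{-1/2})\le Cn_j^{-1/2}.
\]
The trace of $w^{-1}$ on $\cB_j$ is at most $Cj$. Bounding the operator norm by
the Hilbert--Schmidt norm, we get
$\E\|\kappa^2Z\|_w^2\le C\kappa^4j^2n_j^{-1/2}$. By Chebyshev's inequality,
\[
\|\kappa^2Z\|_w\le\tfrac12\varepsilon_0^2\,2^{-j/5}\quad\text{for all }j\ge1,
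\]
outside an event of probability $O(\kappa^4R_0^{-1/2})=o(1)$.

Take first $b=G(0)$. The involution $\mu\mapsto\bar\mu$ preserves $\cS_j$ and
the parity, and changes the sign of $G_\mu(0)$. So the subtracted term vanishes,
which proves~\eqref{g2}. Take next $b=1/n_j$. The subtracted term is then a
bounded diagonal matrix, and we obtain
\[
\|\kappa W_{\cB_j\cS_j}\|_w^2\le C\kappa^2/R_0+\tfrac12\varepsilon_0^2,\qquad
\|\kappa W_{\cS_j\cS_j}\|_w^2\le C\kappa^2/n_j+\tfrac12\varepsilon_0^22^{-j/5}.
\]
Since $\kappa^2/R_0\to0$, this proves~\eqref{g1}.
\end{proof}

\subsection{Proof of theorem~\ref{th2}}

Let $\theta_\chi$ be the eigenphase of $U_N(A)$ on $\varphi_\chi$. Its
eigenphase on $\varphi_{\chi\rho}$ is $\theta_\chi+2\pi E_\rho/N_*$. The angle
$\theta_\chi+2\pi s/N_*$ is uniform on the circle. Hence $\Xi_{N,\kappa}$ can be
realized as the set of numbers $(z-s)N/N_*$, where $z$ runs over the real
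numbers such that $\theta_\chi+2\pi z/N_*$ is an eigenphase of $U_{N,\kappa}$.

We pass to a Hermitian problem by the tangent transformation of~\cite{FGP82}.
Put $\Lambda=\pi(E-z)/N_*$, where $\varphi_*$ is given the energy
$E_{\bar\chi}$. The substitution $\Phi=\exp(-\rmi\Lambda)\Psi$ turns the
eigenvalue equation for~\eqref{U} into
\[
\bigl(\sin\Lambda+\tan(\pi\kappa N^{-1/2}V)\cos\Lambda\bigr)\Psi=0 .
\]
This is the equation $(G(z)^{-1}+P)\cos\Lambda\,\Psi=0$, with the second choice
in~\eqref{G} and
\[
P=\frac{N_*}\pi\tan(\pi\kappa N^{-1/2}V)=\kappa\sqrt N\,V+O(N^{-2/5}).
\]
On the levels to be eliminated we take $\sin\Lambda\,\Psi$ as the unknown, and
on the others $\cos\Lambda\,\Psi$. Then~\eqref{elim} is valid even where
$\cos\Lambda$ vanishes. From now on $|z|\le R_0/2$.

With probability $1-o(1)$ we have $|E_{\bar\chi}|\ge\sqrt N$. Eliminating
$\varphi_*$ then changes each entry of $P$ by $O(N^{-2/5})$. As
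$\Tr w^{-1}\le C\log N$, we are left with $P=\kappa W+\Delta_J(z)$, where
$2^J\le N$ and $\|\Delta_J\|_w\le N^{-1/3}$. By lemmas~\ref{shell}
and~\ref{goodW} we can eliminate all the shells with $j>j_1$. On the remaining
levels $G(z)^{-1}=E-z+O(R^3/N^2)$, and we absorb the error in the correction.
The eigenphases are thus given by the equation
\begin{equation}
\label{red}
\bigl(E-z+\kappa W+\Delta(z)\bigr)\Psi=0\quad\text{on }\cB_{j_1},\qquad
\|\Delta\|_w\le C2^{-j_1/10}.
\end{equation}

Apply lemma~\ref{shell} again, now with $J=j_1$, $j=0$ and the first choice
in~\eqref{G}. We apply it both to~\eqref{red} and to the same equation with
$\Delta=0$. The two resulting corrections on $\cB_0$ have norm at most
$\varepsilon_0R_0$. By Cauchy's estimate their derivatives have norm at most
$1/2$ for $|z|\le R_0/4$. Their difference has norm at most
\[
CR_0\,2^{-j_1/20}=o(1),
\]
because $9\vartheta<(1/8-9\vartheta)/20$. By~\eqref{branch}, the solutions $z$
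of~\eqref{red} with $|z|\le R_0/5$ are matched, up to $o(1)$, with the
eigenvalues of $E+\kappa W$ on $\cB_{j_1}$, and conversely. This range contains
$[s-T-1,s+T+1]$. Finally, corollary~\ref{couple} allows us to replace $W$ by
$\Wt$, which moves the eigenvalues by $o(1)$ with probability $1-o(1)$. This
proves theorem~\ref{th2}.

\section{The limit of strong coupling}
\label{strong}

We now assume the hypotheses of theorem~\ref{th1}, and show that the spectrum of
$H-s$ converges to $\Sine$, uniformly for $s\in[0,g]$. The theorem of
appendix~\ref{appB} does not apply directly to $H$, because the diagonal part is
much larger than the width $\kappa^2$ over which the levels are mixed. We
therefore eliminate the levels beyond a large multiple of $\kappa^2$, and regard
their contribution as part of the deformation. In this section $G$ is the first
function in~\eqref{G}.

\begin{lemma}
\label{goodWt}
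There is a constant $C_0$ such that, as $R_0\to\infty$, all the shells of $H$
are $\varepsilon$-good for $\Wt$ with probability $1-o(1)$, where
$\varepsilon=C_0\kappa R_0^{-1/2}$.
\end{lemma}

\begin{proof}
The entries of $\Wt$ are independent, bounded and centred. So its restriction to
$\cB_j$ has norm at most $C\sqrt{n_j}$, outside an event of probability
$2\exp(-n_j)$~\cite[section~4.4]{Ver18}. This gives~\eqref{g1}.

For~\eqref{g2}, let $i'\le i<j$, and let $x$ and $y$ be real unit vectors
supported on $\cS_i$ and $\cS_{i'}$. The sum
\[
\sum_{\mu\in\cS_j}E_\mu^{-1}\,(\Wt x)_\mu\,(\Wt y)_\mu
\]
has mean zero, by the symmetry $(l,r)\mapsto(-l,-r)$. Its terms are independent,
with subexponential norm $O(1/n_j)$. By Bernstein's inequality it exceeds $t$ in
modulus with probability at most $2\exp(-n_j\min(t,t^2)/C)$. Take
$t=C'j\,(n_i/n_j)^{1/2}$ with $C'$ large, and let $x$ and $y$ run over
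$1/4$-nets, each of which has at most $9^{3n_i}$ elements. We conclude that the
block $(\cS_i,\cS_{i'})$ of $\Wt G_{\cS_j}(0)\Wt$ has norm at most $2t$, outside
an event of probability $\exp(-jR_0)$. Summing over the blocks, we bound the
left-hand side of~\eqref{g2} by
\[
C\kappa^2\sum_{i'\le i<j}\frac{j\,(n_i/n_j)^{1/2}}{(n_in_{i'})^{1/2}}
\le\frac{C\kappa^2}{R_0}\,j^22^{-j/2}.
\]
This is at most $\varepsilon^22^{-j/10}$ if $C_0$ is large, and the
probabilities of the exceptional events add up to $o(1)$.
\end{proof}

\subsection{The effective matrix}

Put $R_0=(C_0\kappa/\varepsilon_0)^2$, and let $w$ be the corresponding weight.
Fix a large integer $L$, and put $R_*=2^LR_0$ and $\cB=\cB_L$. For large $N$ we
have $g\le R_0/4$ and $R_*\le R$. Let $\Delta(z)$ be the correction on $\cB$
obtained by eliminating all the other levels of $H$. It depends only on the
entries of $\Wt$ outside $\cB\times\cB$.

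We apply lemmas~\ref{shell} and~\ref{goodWt} twice to the shells outside $\cB$.
With base radius $R_*$ they give $\|\Delta(z)\|\le C\kappa^2$ for $|z|\le R_*/2$,
and hence a bound on the derivative. With base radius $R_0$ they give a bound in
the weighted norm. Altogether,
\begin{equation}
\label{Dbounds}
\|\Delta(s)\|\le C\kappa^2,\qquad
\sup_{|z|\le R_*/4}\|\Delta'(z)\|\le C2^{-L},\qquad
\|\Delta(s)\|_w\le C2^{-L/10},
\end{equation}
with constants independent of $L$. These bounds hold on an event of probability
$1-o(1)$ that is determined by the entries outside $\cB\times\cB$. We condition
on those entries, and put
\[
H_0:=E-s+\Delta(s),\qquad H_{\mathrm{eff}}:=H_0+\kappa\Wt_{\cB\cB}.
\]
By~\eqref{branch}, the eigenvalues of $H-s$ in any fixed bounded interval are
those of $H_{\mathrm{eff}}$, each multiplied by a factor $1+O(2^{-L})$.

The matrix $H_{\mathrm{eff}}$ has size $n\asymp2^L\kappa^2$, and
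$\|H_0\|\le C2^L\kappa^2$. Since $\sigma_+\sigma_-\ne0$, the matrix
$H_{\mathrm{eff}}/\kappa^2$ satisfies the hypotheses of theorem~\ref{EKS} on the
deformation and on the entries, with constants that depend on $L$. It remains to
compute its density at the origin.

\subsection{The density}

For $0<\eta\le1$, let $M(\rmi\eta)$ be the solution with positive imaginary part
of
\begin{equation}
\label{MDE}
M=\bigl(H_0-\rmi\eta-\kappa^2\,\E[\Wt M\Wt]\bigr)^{-1},
\end{equation}
where all matrices are restricted to $\cB$.

\begin{lemma}
\label{density}
If $L$ is large, and $N$ is large in terms of $L$, then
$\Tr M(\rmi\eta)=\rmi\pi+O(L2^{-L/10})$, uniformly in $\eta$.
\end{lemma}

\begin{proof}
For a matrix $M$, let $m_\pm$ be its traces over the levels of parity $\pm$. Put
$\gamma=\pi\kappa^2(\sigma_+^2+\sigma_-^2)/2$, so that $\gamma\asymp R_0$. For
$\delta\le1/2$ consider the compact convex set
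\[
\mathcal M:=\{M:\ \im M\ge0,\ \ \|M\|\le4/\gamma,\ \ |m_\pm-\rmi\pi/2|\le\delta\}.
\]
The variances depend only on the parities. Hence for $M\in\mathcal M$
\[
\kappa^2\,\E[\Wt M\Wt]=Z+O(\kappa^2\|M\|)=Z+O(1),
\]
where $Z$ is diagonal and equals $\kappa^2(\sigma_+^2m_\pm+\sigma_-^2m_\mp)$ on
the levels of parity $\pm$. These two numbers lie within $\gamma/2$ of
$\rmi\gamma$, so $|E-Z|\ge w/C$. The right-hand side of~\eqref{MDE} is the
inverse of $E-Z$ plus a matrix whose weighted norm is at most
$C2^{-L/10}+Cg/\kappa^2$, by~\eqref{Dbounds}. For large $N$ it therefore equals
\begin{equation}
\label{image}
(E-Z)^{-1}+w^{-1/2}\,O(2^{-L/10})\,w^{-1/2}.
\end{equation}
This matrix has norm at most $4/\gamma$. Its imaginary part is positive, because
$M\mapsto\E[\Wt M\Wt]$ preserves positivity.

The trace of $w^{-1}$ on $\cB$ is $O(L)$, so the second term in~\eqref{image}
contributes $O(L2^{-L/10})$ to each partial trace. Any two consecutive energies
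carry $g$ levels of each parity. For $|\zeta-\rmi\gamma|\le\gamma/2$, the sum
over the levels of either parity is therefore
\[
\sum_\rho\frac1{E_\rho-\zeta}=\frac12\int_{-R_*}^{R_*}\frac{\mathrm dx}{x-\zeta}
+O(g/\gamma)=\frac{\rmi\pi}2+O(2^{-L}+g/\kappa^2).
\]
None of the constants depends on $\delta$. Taking $\delta=C'L2^{-L/10}$ with $C'$
large, we see that $\mathcal M$ contains $(E-\rmi\gamma)^{-1}$ and is mapped into
itself by the right-hand side of~\eqref{MDE}. By Brouwer's theorem it contains a
fixed point. By uniqueness, this is $M(\rmi\eta)$.
\end{proof}

\subsection{Proof of theorem~\ref{th1}}

By lemma~\ref{density}, the self-consistent number of eigenvalues of
$H_{\mathrm{eff}}$ per unit length at the origin is
\[
\varrho=\pi^{-1}\lim_{\eta\to0}\im\Tr M(\rmi\eta)=1+O(L2^{-L/10}).
\]
Theorem~\ref{EKS} now shows that, for fixed $L$, the spectrum of
$\varrho H_{\mathrm{eff}}$ converges to $\Sine$, uniformly in $s$ and in the
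entries on which we conditioned. The eigenvalues of $H-s$ in a bounded interval
differ from these by factors $1+O(L2^{-L/10})$. Since $L$ is arbitrary, the
spectrum of $H-s$ converges to $\Sine$. By theorem~\ref{th2}, so does
$\Xi_{N,\kappa}$.

Let $\mu_N$ be the empirical distribution of the normalized spacings. The
probability that $\Xi_{N,\kappa}$ has no point in $[0,t]$ is
$\int\max(x-t,0)\,\mathrm d\mu_N(x)$. These convex functions of $t$ converge to
the gap probability of $\Sine$, which is differentiable. Hence their derivatives
$-\mu_N((t,\infty))$ converge as well, and this is the convergence of $\mu_N$ to
the COE spacing distribution. \qed

\appendix

\section{Convolution on the multiplicative group}
\label{appA}

We work with $\ell$-adic sheaves over $\F$, and \emph{geometric} refers to the
algebraic closure of $\F$. The Kummer and Artin--Schreier sheaves are denoted by
$\cL_\rho$ and $\cL_\psi$. A perverse sheaf on $\Gm$ is \emph{negligible} if all
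its geometric constituents are shifted Kummer sheaves. Facts (i) and (ii) are
in~\cite{GL96} and~\cite[chapters~2--4]{Kat12}; the statements on weights rest on
Deligne's theorem~\cite{Del80}.

\begin{itemize}
\item[(i)] Modulo negligible objects, the geometric perverse sheaves on $\Gm$
form a neutral Tannakian category. The tensor product is multiplicative
convolution, and the unit is the skyscraper sheaf $\delta_1$. The dual
$\cP^\vee$ is the pull-back of the Verdier dual of $\cP$ by $t\mapsto1/t$. The
dimension of an object is its Euler characteristic.

\item[(ii)] Take finitely many perverse sheaves that are geometrically
irreducible, not negligible, and pure of weight zero. Their $!$-convolution is
perverse and mixed of weight at most zero, and its trace function is the
convolution of the trace functions. It maps onto the middle convolution, with
negligible kernel. The middle convolution is pure, hence geometrically
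semisimple, and represents the tensor product.

\item[(iii)] If a geometrically irreducible object is not isomorphic to any
nontrivial multiplicative translate of itself, then the identity component of
its geometric Tannakian group acts irreducibly~\cite[corollary~8.3]{Kat12}.

\item[(iv)] The Kloosterman sheaf $\Kl_\eta$, with trace function
$x\mapsto-\sum_{y_1y_2=x}\eta(y_1)\psi(y_1+y_2)$, is lisse of rank two on $\Gm$
and geometrically irreducible. At $0$ it is tame, with characters $\eta$ and
$1$. After pull-back by $x=y^2$, the wild inertia group at $\infty$ acts as on
$\cL_{\psi(2y)}\oplus\cL_{\psi(-2y)}$~\cite[chapters~4, 7 and~10]{Kat88}.

\item[(v)] Consider a subvariety of affine $n$-space defined by $O(1)$
equations of degree $O(n)$, from which $O(n)$ hyperplanes are removed. Take as
coefficients the product of an Artin--Schreier sheaf of a linear function and of
Kummer sheaves of the equations of these hyperplanes. Then the sum of the
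compactly supported Betti numbers is at most $(Cn)^{Cn}$, uniformly in the field
and the characters. This is a special case of~\cite[theorem~12]{Kat01}.
\end{itemize}

\section{Universality for deformed Wigner matrices}
\label{appB}

The following is the special case of~\cite[corollary~2.6]{EKS19} in which the
entries are bounded and independent.

\begin{theorem}
\label{EKS}
Fix $K\ge1$. Let $H_0$ be a real symmetric $n\times n$ matrix with
$\|H_0\|\le K$. Let $X$ be a real symmetric random matrix whose entries on and
above the diagonal are independent and centred, with $|X_{ij}|\le Kn^{-1/2}$ and
$\E X_{ij}^2\ge1/Kn$. For $\im z>0$ let $M(z)$ be the solution with $\im M>0$ of
\[
M=\bigl(H_0-z-\E[XMX]\bigr)^{-1},
\]
and put $\varrho=\pi^{-1}\lim_{\eta\to0}\im\Tr M(\rmi\eta)$. Suppose that
$\varrho\ge n/K$. Then, as $n\to\infty$, the correlation functions of the
spectrum of $\varrho(H_0+X)$ converge vaguely to those of $\Sine$, uniformly for
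given $K$.
\end{theorem}

The solution $M(z)$ exists and is unique by~\cite{HRS07}. The process $\Sine$ is
determined by its correlation functions, so the convergence also holds in
distribution.

\section{Proof of corollary~\ref{cor1}}
\label{appC}

Kurlberg~\cite{Kur03} proved, under the generalized Riemann hypothesis, that
$\ord(A,N)\ge N/f(N)$ for almost all primes $N$, whenever $f$ increases to
infinity. Taking $f=\log\log N$ gives $g\le\kappa$ for almost all split primes.
This proves (ii).

For (i) we follow Gupta and Murty~\cite{GM84} and Heath-Brown~\cite{HeB86}; see
also~\cite{Nar88}. Take three cat maps whose eigenvalues
$\lambda_1,\lambda_2,\lambda_3$ lie in distinct real quadratic fields. It is
enough to show that one of them has $g\le2$ for infinitely many split primes. The
$\lambda_i$ are multiplicatively independent, since their logarithmic embeddings
transform under distinct characters of the Galois group of the compositum.

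Let $v$ be $16$ times the product of the three discriminants. Every large prime
$N\equiv-1\bmod v$ splits in all three fields. By~\cite[lemma~1]{HeB86} there are
$\alpha>1/4$ and $\delta>0$ such that the number of these primes up to $x$ with
the following property is $\gg x/\log^2x$: the integer $m=(N-1)/2$ is either
prime, or a product $p_1p_2$ of two primes with
$m^\alpha\le p_1\le m^{1/2-\delta}$.

Suppose that $r$ independent units generate a group of order at most $y$ modulo a
prime above $N$. By the pigeonhole principle, $N$ then divides the norm of
$\prod\lambda_i^{a_i}-1$ for some nonzero vector with $|a_i|\le y^{1/r}+1$. There
are $O(y)$ such vectors, and each norm has $O(y^{1/r})$ prime factors. So this
happens for $O(y^{1+1/r})$ primes.

Now suppose that all three maps have $g>2$ at one of Heath-Brown's primes. Then
either some $\lambda_i$ has order at most $2x^{1/2-\delta}$, or all three orders
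divide $2p_2$. In the second case the three units generate a group of order
$O(x^{1-\alpha})$. The number of such primes up to $x$ is therefore
\[
O\bigl(x^{1-2\delta}+x^{4(1-\alpha)/3}\bigr)=o(x/\log^2x).
\]
Hence at least one of the three maps has $g\le2$ infinitely often.

\end{document}
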